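\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}
\newcommand{\YY}{\mathbb Y}
\newcommand{\WW}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ju}{\langle u\rangle}
\newcommand{\jn}{\langle n\rangle}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ls}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
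\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Lenard--Balescu equation with Coulomb potential near Maxwellian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Lenard--Balescu equation, distant Coulomb encounters are screened by the plasma itself, so no cutoff on small deviation angles is needed. For the Coulomb potential the dielectric function is not bounded away from zero and the collision kernel grows exponentially. Well-posedness near Maxwellian, even locally in time, was left open by Strain and by Duerinckx and Winter. We treat the spatially inhomogeneous equation on the torus, with the usual truncation $|k|\le\Lambda$ of close encounters and no truncation of distant ones. (i) We prove global well-posedness and relaxation to equilibrium for small relative perturbations of the Maxwellian, uniformly in $\Lambda\ge3$. (ii) We prove that the solution stays within $O(1/\ln\Lambda)$ of the solution of the Landau equation for all time. The proof rests on a barrier that follows a front moving through the Maxwellian tail, pointwise hypoelliptic bounds with sharp velocity weights, and an integration by parts in the direction of the wave vector.
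\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The Coulomb logarithm in Landau's equation \cite{Landau} is usually obtained by discarding distant encounters by hand. This paper obtains it from a model which keeps them.

\subsection{Review of screening}
\subsubsection{The cutoff Rutherford cross section}
The momentum transfer of the Rutherford cross section diverges logarithmically at small angles. Landau removed all angles below some $\theta_{\min}$, on the ground that the plasma screens the field beyond the Debye length. He and Zhou \cite{HZ} justified the rest of his argument near Maxwellian on the torus. They showed that the Boltzmann equation with this cutoff is globally well posed, and that it differs from the Landau equation by $O(|\ln\theta_{\min}|^{-1})$ for all time. Convergence of renormalized solutions is due to Alexandre and Villani \cite{AV}. In these works the screening is prescribed in the cross section.

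\subsubsection{The Lenard--Balescu equation}
Lenard \cite{Lenard} and Balescu \cite{Balescu} computed the screening from the distribution function. We measure wave vectors in inverse Debye lengths and let $\Lambda$ be the ratio of the Debye length to the Landau length. As in \cite{HZ}, the Coulomb logarithm $L:=\ln\Lambda$ is scaled out. For $x\in\TT^3$ and $v\in\R^3$ the equation reads
\begin{equation}\label{LB}
\pa_tF+v\cdot\na_xF=Q_\Lambda(F):=\na_v\cdot\int_{\R^3}B_\Lambda\,(F_*\na F-F\na_*F_*)\,dv_*,
\end{equation}
where
\[
B_\Lambda=\frac1L\int_{|k|\le\Lambda}\frac{k\otimes k}{|k|^4}\,\frac{\delta(k\cdot(v-v_*))}{|\varepsilon(k,k\cdot v)|^2}\,dk,\qquad
\varepsilon(k,k\cdot v)=1+\frac1{|k|^2}\int\frac{k\cdot\na F(v_*)\,dv_*}{k\cdot(v-v_*)-i0}.
\]
The bound $|k|\le\Lambda$ belongs to the model: it excludes close encounters, which are not weak. Nothing is removed at small $k$. We let $Q_\infty$ be the Landau operator, whose kernel is
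\[
B_\infty=\int_{\Sp}\omega\otimes\omega\,\delta(\omega\cdot z)\,d\omega=\frac\pi{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big),\qquad z=v-v_*.
\]

\subsubsection{Known results}
The linearized Coulomb problem was studied by Merchant and Liboff \cite{ML} and by Strain \cite{Strain}, who found that the kernel at the Maxwellian grows exponentially in velocity. Duerinckx and Winter \cite{DW} proved global well-posedness near Maxwellian, and a Landau limit, for the homogeneous equation with a smooth integrable potential. Jung and Nguyen \cite{JN} extended the well-posedness result to the torus. For such potentials $|\varepsilon|\sim1$, and Guo's energy method \cite{Guo} can be adapted. For the Coulomb potential, the introduction of \cite{DW} records even local well-posedness near Maxwellian as open; see also \cite[p.~64]{AV}.

\subsection{Reformulation of the equation}
For $\omega\in\Sp$ and $u\in\R$, let $\cR f(\omega,u)$ be the integral of $f$ over the plane $\omega\cdot v=u$. A prime denotes $\pa_u$. Inside an integral over $\omega$ we always set $u=\omega\cdot v$. We write $\cR^*h(v)=\int_{\Sp}h(\omega,u)\,d\omega$ and $D_\omega=\omega\cdot\na_v$. For $k=|k|\omega$ we have $\varepsilon=1+|k|^{-2}\Psi(\omega,u)$, where
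\[
\Psi=P+i\pi(\cR F)',\qquad P={\rm p.v.}\!\int\frac{(\cR F)'(\omega,s)}{u-s}\,ds .
\]
Polar coordinates in $k$ give
\begin{equation}\label{kappa}
Q_\Lambda(F)=\int_{\Sp}D_\omega\big[\kappa\,(\cR F\,D_\omega F-F(\cR F)')\big]d\omega,\qquad
\kappa=\frac1{2L}\int_0^{\Lambda^2}\frac{s\,ds}{|s+\Psi|^2}.
\end{equation}
For $\Lambda=\infty$ we put $\kappa=1$ and $L^{-1}=0$.

Let $\mu$ and $\mu_1$ be the standard Gaussian densities on $\R^3$ and $\R$. Set
\[
F=\mu(1+g),\qquad \bar g=\cR(\mu g)/\mu_1,\qquad \phi=\ln(1+\bar g),\qquad d=\kappa\,\cR F,
\]
and let $d_0(u)$, $P_0(u)$ be the values of $d$, $P$ at $g=0$. Then \eqref{LB} becomes
\begin{equation}\label{eqg}
\pa_tg+v\cdot\na_xg=\int_{\Sp}(D_\omega-u)\big[d\,(D_\omega g-(1+g)\phi')\big]d\omega=:-\cL g+\cN(g).
\end{equation}
The linear part is $\cL=\cA+\cK$, where
\begin{gather*}
\cA g=-\mu^{-1}\na_v\cdot(\mu A\na_vg),\qquad A(v)=\int_{\Sp}\omega\otimes\omega\,d_0(u)\,d\omega,\\
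\cK g=K[d_0,\bar g],\qquad K[\mathsf d,h]:=\cR^*\big[(\pa_u-u)(\mathsf d\,h')\big].
\end{gather*}
The bracket in \eqref{eqg}, multiplied by $\mu$, has integral zero on each plane $\omega\cdot v=u$. So does its linearization. Hence $\cL g$ and $\cN(g)$ are orthogonal to $1,v,|v|^2$ in $L^2(\mu\,dv)$. We say that $g$ has \emph{zero moments} if $\iint(1,v,|v|^2)\,g\mu\,dv\,dx=0$.

\subsection{Main results}
Put
\[
\|g\|^2=\iint g^2\mu\,dv\,dx,\qquad \|g_0\|_*=\sum_{|\gamma|\le3}\sup_{x,v}\,\langle v\rangle^{3/4}|\pa^\gamma_{x,v}g_0|.
\]
The weighted H\"older space $\XX$ is defined in \S\ref{notation}. A solution is \emph{classical} if $g$, $\na_vg$, $\na^2_vg$ and $(\pa_t+v\cdot\na_x)g$ are continuous and \eqref{eqg} holds pointwise.

\begin{thm}\label{main}
There are universal constants $\delta_0,\delta_1,c,C>0$ with the following property. Let $3\le\Lambda\le\infty$, and let $g_0$ have zero moments and satisfy $\|g_0\|_*\le\delta_0$.
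\begin{enumerate}
\item {\bf (Global well-posedness)} Equation \eqref{LB} has a global classical solution $F^\Lambda=\mu(1+g^\Lambda)$ with $g^\Lambda(0)=g_0$ and $\|g^\Lambda\|_\XX\le C\|g_0\|_*$. It is the only solution with $\|g\|_\XX\le\delta_1$, and the map $g_0\mapsto g^\Lambda\in\XX$ is Lipschitz. The dielectric function never vanishes, $F^\Lambda\ge\mu/2$, and
\[
|g^\Lambda|\le C\|g_0\|_*\langle v\rangle^{-3/10},\qquad |\na_vg^\Lambda|\le C\|g_0\|_*\langle v\rangle^{4/5}.
\]
\item {\bf (Relaxation)} $\|g^\Lambda(t)\|\le C\|g_0\|_*\exp(-ct^{2/3})$.
\item {\bf (Landau approximation)} If $F^\infty=\mu(1+g^\infty)$ is the solution of the Landau equation with the same datum, then
\[
\sup_{t\ge0}\|g^\Lambda(t)-g^\infty(t)\|\le\frac{C\|g_0\|_*}{\ln\Lambda}.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
No symmetry is assumed, and $\Lambda$ need not be large. Part (3) is the counterpart of the asymptotic formula of \cite{HZ}, with the screening now produced by the solution.
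\end{rmk}

\begin{rmk}\label{tail}
The usual smallness of $\mu^{-1/2}(F_0-\mu)$ does not keep the kernel finite. Take $0\le\psi\in C_c^\infty(B_1)$ with $\psi(0)>0$, and let $F_0=\mu+\mu(Re_1)^{3/4}\psi(v-Re_1)$. As $R\to\infty$, $\mu^{-1/2}(F_0-\mu)\to0$ in every polynomially weighted Sobolev space. For large $R$ we have $\cR F_0(e_1,R)>\cR F_0(e_1,R\pm1)$, so $\cR F_0(e_1,\cdot)$ has a critical point in $(R-1,R+1)$. There $\Psi=-R^{-2}(1+o(1))$ is real and negative, and $\kappa=\infty$.
\end{rmk}

\begin{rmk}
The local density, velocity and temperature of $F_0$ may all depend on $x$, but we require $F_0/\mu\to1$ as $|v|\to\infty$. As in \cite{HZ,JN}, there is one species and no macroscopic electric field. We do not treat large data or remove the short-range truncation.
\end{rmk}

\subsection{Main difficulties}
\begin{itemize}
\item[\bf(D1)] For large $|u|$ the integral in \eqref{kappa} is dominated by the plasma-wave resonance $s=-P$, which gives $d\approx|P|/(2L|u-\phi'|)$. One must therefore keep $|\phi'|\ll|u|$ at all velocities and all times. Norms with a Gaussian weight on $g$ cannot do this.
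\item[\bf(D2)] The drift in $\cA$ carries $g$ outwards, so a fixed decaying weight is not a supersolution. Moreover $\cK$ is critical: at large velocities it acts at the same rate as the angular diffusion.
\item[\bf(D3)] The equation is quasilinear, and $d$ contains a Hilbert transform in $u$. This operator does not preserve the H\"older regularity in $x$ that kinetic Schauder estimates require.
\end{itemize}

\subsection{Ideas and strategies}
For (D1) we estimate $g=F/\mu-1$ and two velocity derivatives pointwise. In this unknown the exponential growth of the kernel cancels (Lemma \ref{lemD}). The resonance is classical in plasma physics \cite{LP}, and Radon transforms were used for smooth potentials in \cite{DW}.

For (D2) we use a weight that peaks on a moving front $t=\Theta(v)$. Such a front was described formally for the Landau equation in \cite{MRC}. Diffusion across the front makes the weight decay (Lemma \ref{barrier}). The identity \eqref{trade} turns the critical derivative in $\cK$ into an angular one. Lemma \ref{bern} controls that derivative, by a pointwise version of H\'erau's twisted functional \cite{Herau,Villani} in the spirit of \cite{Baudoin}. The resonance strengthens the radial drift by a logarithm, and this makes the tail of $\cK$ small for every $\Lambda$.

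For (D3) we recover the loss after averaging in $\omega$, using the Fourier slice theorem (Lemma \ref{hilbert}). The passage from $L^2$ decay to pointwise decay follows the general pattern of \cite{Guo10,GMM}.

\subsection{Notations, function spaces and organization of the paper}\label{notation}
Constants in $\ls$ and $\sim$ never depend on $\Lambda$. We write
\[
\rho=|v|,\quad r=\langle v\rangle,\quad T=1+t,\quad \ell=1+L^{-1}\ln r,\quad \alpha=1/50 .
\]
We fix an even cutoff $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. The class $\fS$ consists of smooth functions $c(v)$ with $|\pa^\gamma c|\ls_\gamma r^{-|\gamma|}$.

Let $a(v)$ be the eigenvalue of $A(v)$ in the direction $v$. Define two families of six vector fields,
\[
V=(a^{1/2}\na_v,\ r^{-3/2}v\times\na_v),\qquad X=[V,v\cdot\na_x]=(a^{1/2}\na_x,\ r^{-3/2}v\times\na_x).
\]
Let $\Theta$ be the radial function determined for $\rho\ge1$ by
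\[
\Theta|_{\rho=1}=1,\qquad\pa_\rho\Theta=(\mu\rho^2a)^{-1}\int_\rho^\infty\mu s^2ds,
\]
and extended smoothly to $\rho\le1$, with $\Theta\sim1$ and uniformly bounded derivatives there. Our weights are
\begin{gather*}
\lambda=T^{-1}+\Theta^{-1},\qquad H=(|t-\Theta|+\Theta/r)^{-1/4},\qquad m=T^{-19/20}H,\\
w_0=\lambda^{-1}m,\qquad w_1=r^{3/2}\lambda^{-1/2}m,\qquad w_2=r^3\lambda^{-\alpha}m .
\end{gather*}
When they bound a function of $(\omega,u)$, they are evaluated at $\rho=|u|$.

With $|\xi|_v=|A(v)^{-1/2}\xi|$, put
\[
\|f\|_v=\sup_x|f(x,v)|+\sup_{x,\tilde x\in\R^3,\ |v-\tilde v|_v\le1}\frac{|f(x,v)-f(\tilde x,\tilde v)|}{|x-\tilde x|_v^{\alpha/3}+|v-\tilde v|_v^\alpha}.
\]
Note that $\|fg\|_v\ls\|f\|_v\|g\|_v$. For continuous $g$ and $N$ we define
\begin{align*}
\|g\|_\XX&=\sup_{t,v}\frac{\lambda\|g\|_v+\lambda^{1/2}\|Vg\|_v+\lambda^\alpha\|V^2g\|_v}{m}+\sup_tT^{6/5}\|\mu^{1/2}g\|_{C^{1/3}(\TT^3\times\R^3)},\\
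\|N\|_\YY&=\sup_{t,x,v}\frac{|N|+\lambda^\alpha\|N\|_v}{m},\qquad\qquad \|N\|_\WW^2=\int_0^\infty T^{12/5}\|N\|_{A'}^2\,dt .
\end{align*}
Here $\|g\|_A^2=\iint(A\na_vg\cdot\na_vg+g^2/r)\mu$, and $\|\cdot\|_{A'}$ is the dual norm for the inner product $\langle\cdot,\cdot\rangle$ of $L^2(\mu)$. The estimates below hold with the same constants if time is restricted to an interval $[0,t_*]$.

Section 2 describes the coefficients and proves coercivity. Section 3 gives pointwise estimates for the local part of the equation. Section 4 bounds $\cK$ and $\cN$, and Section 5 proves Theorem \ref{main}. The Appendix contains the Schauder estimate we quote and the lemma on the Hilbert transform.

\section{Coercivity estimate}
\subsection{Elementary results}
\begin{lem}\label{lemD}
Put $y=(\bar g,\ \phi'/\ju,\ \ju^2(P-P_0))$. There are $c_*>0$ and a smooth function $\cD$ on $\R\times\{|y|\le c_*\}$, depending on $\Lambda$, such that $|y|\le c_*$ implies $\Psi\notin(-\infty,0]$ and
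\begin{equation}\label{dform}
d=\mu_1(1+y_1)+L^{-1}\cD(u,y).
\end{equation}
For all $i$ and $\gamma$,
\begin{equation}\label{Dbound}
|\pa_u^i\pa_y^\gamma\cD|\ls\ju^{-3-i},\qquad|\pa_u^i\pa_y^\gamma\pa_{y_1}\cD|\ls\mu_1^{1/2}.
\end{equation}
The function $d_0$ is even, and $d_0\sim\mu_1+L^{-1}\ju^{-3}$.
\end{lem}
\begin{proof}
In terms of $y$,
\[
\Psi=P_0+y_3\ju^{-2}-i\pi\mu_1(1+y_1)(u-\ju y_2).
\]
Here $P_0=1-ue^{-u^2/2}\int_0^ue^{s^2/2}ds=-u^{-2}+O(u^{-4})$, and this expansion may be differentiated. From $s|s+\Psi|^{-2}=\Im\big(\Psi/(s+\Psi)\big)/\Im\Psi$ we get
\[
\kappa=1+\frac{j}{2L},\qquad j=\frac{\Im G(\Psi)}{\Im\Psi},\qquad G(z)=z\ln(1+z/\Lambda^2)-z\ln z .
\]
So \eqref{dform} holds with $\cD=\frac12\mu_1(1+y_1)j$.

Let $|u|\ge u_0$ with $u_0$ large, and $|y|\le1/4$. Then $-\Re\Psi\sim u^{-2}$ and $0<|\Im\Psi|\ls|u|\mu_1$. Since $\ln z=\ln(-z)+i\pi\,{\rm sgn}\Im z$,
\[
\cD=-\frac{P_0+y_3\ju^{-2}}{2|u-\ju y_2|}+\frac{\mu_1(1+y_1)}2\,\frac{\Im\tilde G(\Psi)}{\Im\Psi},\qquad\tilde G(z)=z\ln(1+z/\Lambda^2)-z\ln(-z).
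\]
The function $\tilde G$ is holomorphic and bounded on a disc of radius $\sim u^{-2}$ about $\Re\Psi$, and it is real on the real axis. Hence every derivative of the last quotient grows at most polynomially in $u$. This gives \eqref{Dbound} and $\cD(u,0)\sim|u|^{-3}$ for $|u|\ge u_0$.

At $y=0$, $\Im\Psi$ vanishes only at $u=0$, where $\Psi=1$. So for $|u|\le u_0$ and small $c_*$, $\Psi$ stays in a compact subset of $\mathbb C\setminus(-\infty,0]$. On the slit plane $G$ is holomorphic, locally bounded uniformly in $\Lambda$, and real on $(0,\infty)$. Thus $j$ has bounded derivatives of all orders. Finally, $\kappa\gtrsim L^{-1}\int_0^{\Lambda^2}s(s+C)^{-2}ds\gtrsim1$ in this range. Evenness follows because $u\mapsto-u$ conjugates $\Psi$ at $y=0$.
\end{proof}

\begin{lem}\label{lemA}
We have $a\sim\ell r^{-3}$ and $|\pa^\gamma a|\ls r^{-|\gamma|}a$, and the eigenvalue of $A$ on $v^\perp$ is $\sim r^{-1}$. Moreover $A\na_vf\cdot\na_vf\sim|Vf|^2$, $A\na_xf\cdot\na_xf\sim|Xf|^2$, and
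\begin{equation}\label{Aform}
\cA=-\sum_{i=1}^6c_iV_i^2+c_0\,a\,v\cdot\na_v\qquad\text{with radial }c_i\in\fS .
\end{equation}
Finally $\Theta\sim1/a$, and for $\rho\ge1$ we have $\pa_\rho\Theta\sim\Theta/\rho$ and $\cA\Theta=1$.
\end{lem}
\begin{proof}
The two eigenvalues are
\[
a=2\pi\int_{-1}^1s^2d_0(s\rho)\,ds,\qquad a_\perp=\pi\int_{-1}^1(1-s^2)d_0(s\rho)\,ds .
\]
They are smooth and even in $\rho$, and equal at $\rho=0$. Lemma \ref{lemD} gives the stated bounds. It also gives $r^3\beta\in\fS$ for $\beta=(a_\perp-a)/\rho^2$. Since $A=aI+\beta(\rho^2I-v\otimes v)$,
\[
\cA=-\mu^{-1}\na\cdot(\mu a\na)-\beta\,(v\times\na)^2,
\]
which is \eqref{Aform}. The claims on $\Theta$ follow from its definition and from $\int_\rho^\infty\mu s^2ds\sim\rho\mu$ for $\rho\ge1$.
\end{proof}

Near a point $(t_0,x_0,v_0)$ we use, as in \cite{CSS}, the variables
\begin{equation}\label{chart}
t=t_0+\tilde t,\qquad x=x_0+\tilde tv_0+A(v_0)^{1/2}\tilde x,\qquad v=v_0+A(v_0)^{1/2}\tilde v .
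\end{equation}
They preserve $\pa_t+v\cdot\na_x$. For $|\tilde v|\le2$ we have $|v-v_0|\ls\langle v_0\rangle^{-1/2}$. Hence the coefficients of $V$ in the basis $\na_{\tilde v}$ differ from their values at $\tilde v=0$ by $O(\langle v_0\rangle^{-1/2})$, in every $C^k$ norm. The drift in \eqref{Aform} has size $ra^{1/2}\ls1$ in these variables. So $A(v)\sim A(v_0)$ for $|\tilde v|\le2$, and $\cA$ becomes uniformly elliptic with uniformly smooth coefficients.

\begin{lem}\label{weights}
The functions $\ln\lambda$ and $\ln m$ are uniformly Lipschitz in $(t,v)$, and
\begin{gather}
r^{-3/4}T^{-6/5}\ls m\ls r^{1/4}T^{-6/5},\qquad w_0+T^{-6/5}\ls w_1,\qquad w_1+w_1^2\ls w_2,\label{w1}\\
w_0\ls r^{-3/10},\qquad w_1\ls\min\{r^{4/5}T^{-1/4},\,r^{6/5}T^{-1/2}\},\qquad w_2\ls r^{23/10}T^{-1/2}.\label{w2}
\end{gather}
With $n=\omega\times v$ and $p(\omega,v)=1+\ju\jn^{-1}+\ju^2\jn^{-4}$,
\begin{equation}\label{avg}
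\int_{\Sp}p(\omega,v)\,m(t,u)\,d\omega\ls m(t,v).
\end{equation}
\end{lem}
\begin{proof}
The first claim follows from $|\na\Theta|\ls\Theta/r$. We have
\[
r^{29/10}\ls\Theta\ls r^3,\qquad (T+\Theta)^{-1/4}\ls H\ls r^{1/4}(T+\Theta)^{-1/4},
\]
which gives the bounds on $m$. If $T\le\Theta/2$, then $\lambda\sim1/T$ and $m\sim T^{-19/20}\Theta^{-1/4}$. If $T\ge\Theta/2$, then $\lambda\sim1/\Theta$ and $m\ls r^{1/4}T^{-6/5}$. In each case \eqref{w2} follows by substitution. The rest of \eqref{w1} follows from $r^{-3}\ls\lambda\ls1$ and $w_1^2=r^3mw_0$.

In \eqref{avg} we may assume $\rho\ge2$. Then $d\omega$ reduces to $2\pi\,du/\rho$ on $[-\rho,\rho]$, and $|n|^2=\rho^2-u^2$. In particular $\int p\,d\omega\ls1$. This handles $|u|\ge\rho-1$, where $H(t,u)\sim H(t,\rho)$. For $|u|\le\rho-1$ we have $p\ls(1-|u|/\rho)^{-1/2}$, which is bounded in $L^{3/2}(du/\rho)$. Using $\Theta$ as the variable of integration, for $1\le R\le\rho$ we get
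\[
\Big(\frac1R\int_R^{2R}H^3du\Big)^{1/3}\ls(T+\Theta(R))^{-1/4}\ls(\rho/R)^{3/4}H(t,\rho).
\]
The same bound with $R=1$ holds on $[0,1]$. By H\"older's inequality, the range $\ju\sim R$ contributes at most $C(R/\rho)^{1/4}m(t,\rho)$. Sum over dyadic $R$.
\end{proof}

\subsection{Dissipation of the linearized equation}
Let $\PP$ be the orthogonal projection of $L^2(\mu\,dv)$ onto ${\rm span}\{1,v,|v|^2\}$, and let $g^\perp=g-\PP g$. Integration by parts gives
\begin{equation}\label{form}
\langle\cL g,h\rangle=\iiint d_0\,(D_\omega g-\bar g')(D_\omega h-\bar h')\,\mu\,d\omega\,dv\,dx .
\end{equation}
We quote the coercivity of the linearized Landau operator \cite{Guo}. In our notation it says that $\langle\cL g,g\rangle\gtrsim\|g^\perp\|_A^2$ when $\Lambda=\infty$.

\begin{prop}\label{hypo}
There is a quadratic form $\cE(g)\sim\|g\|^2$ with the following property. If $\pa_tg+v\cdot\na_xg+\cL g=N$ and $g$ has zero moments, then
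\[
\frac d{dt}\cE(g)+c\|g\|_A^2\le C\|N\|_{A'}^2 .
\]
\end{prop}
We apply this only when $g$, $\na_vg$, $\na_v^2g$ and $N$ grow at most polynomially. The computation is then justified by mollifying in $x$.
\begin{proof}
Since $d_0\gtrsim\mu_1$, \eqref{form} and the Landau estimate give
\[
\langle\cL g,g\rangle\gtrsim\iint(r^{-3}|\na_vg^\perp|^2+r^{-1}|g^\perp|^2)\mu .
\]
For $h=g^\perp$, \eqref{form} also gives
\[
\iint A\na_vh\cdot\na_vh\,\mu=\langle\cL g,g\rangle+\iiint d_0|\bar h'|^2\mu_1\,du\,d\omega\,dx .
\]
By Cauchy--Schwarz, $|\bar h'|^2$ is at most a constant times the Gaussian average of $\jn^{-3}|\na_vh|^2$ over the plane. Since $d_0\jn^{-3}\ls r^{-3}$, we conclude that $\langle\cL g,g\rangle\gtrsim\|g^\perp\|_A^2$ for all $\Lambda$.

For $\PP g$ we use a compensator of Kawashima's type \cite{Kawashima}. Fix a Fourier mode $k\ne0$ in $x$. Let $b$ be multiplication by $v\cdot k/|k|$, let $\Pi$ be the projection onto constants, and put $J_k=(I-\PP)b\PP+\eta\,b\Pi$. For $h=h_0+h_1\cdot v+h_2(|v|^2-3)$,
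\[
\Re\langle[b,J_k]h,h\rangle=\|(bh)^\perp\|^2+\eta\big(|h_0|^2+2\Re(h_0\overline{h_2})-|h_1\cdot k|^2/|k|^2\big).
\]
The first term is $\gtrsim|h_1|^2+|h_2|^2$, so the right side is $\gtrsim\|h\|^2$ for small $\eta$. Set $\mathcal I=\sum_{k\ne0}|k|^{-1}\Im\langle J_k\hat g_k,\hat g_k\rangle$. The transport term contributes $\sum_k\Re\langle[b,J_k]\hat g_k,\hat g_k\rangle$ to $d\mathcal I/dt$. The operators $J_k$ and $[b,J_k]$ have polynomial kernels with bounded coefficients, and $\PP\hat g_0=0$. Therefore
\[
\frac{d\mathcal I}{dt}\ge c\|\PP g\|^2-C\|g^\perp\|_A^2-C\|N\|_{A'}^2 .
\]
Take $\cE=\|g\|^2-\eta_1\mathcal I$ with $\eta_1$ small.
\end{proof}

\section{Pointwise estimate}
Put $\cB=\pa_t+v\cdot\na_x+\cA$ and $U=Ma/r$. The universal constant $M$ is taken so large that Lemmas \ref{barrier} and \ref{bern} hold. Let $S_t$ be the Feynman--Kac semigroup of $(\cB+U)f=0$. The underlying diffusion has smooth coefficients with bounded derivatives. So for $f\in C_c^\infty$, $S_tf$ is smooth with derivatives bounded locally in time, and the comparison principle holds for functions of polynomial growth. The semigroup is a contraction on $L^2(\mu)$.

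\subsection{A barrier along the front}
Fix a smooth nonincreasing function $\theta$ with $\theta=1$ on $[0,2]$ and $\theta(z)=2/z$ for $z\ge4$.

\begin{lem}\label{barrier}
For $0\le s\le t$ we have $S_{t-s}\big(H(s)^2\big)\ls\langle(t-s)/\Theta\rangle^{-4}H(t)^2$.
\end{lem}
\begin{proof}
Define a radial function $\Sigma$ for $\rho\ge1$ by
\[
\Sigma|_{\rho=1}=1,\qquad\pa_\rho\Sigma=(\mu\rho^2a)^{-1}\int_\rho^\infty\mu s^2a\,(\pa_\rho\Theta)^2ds,
\]
and extend it to $\rho\le1$ in the same way as $\Theta$. Then $\Sigma\sim(\Theta/r)^2$. For $\rho\ge1$ we also have $\pa_\rho\Sigma\sim\Sigma/\rho$ and $\cA\Sigma=a(\pa_\rho\Theta)^2$.

Let $\Upsilon(\tau,\sigma)$ solve the heat equation $\Upsilon_\sigma=\Upsilon_{\tau\tau}$ with $\Upsilon(\tau,0)=|\tau|^{-1/2}$. By scaling, $\Upsilon\sim(|\tau|+\sqrt\sigma)^{-1/2}$ and $|\pa_\tau^i\Upsilon|\ls\sigma^{-i/2}\Upsilon$. Thus $\Phi=\Upsilon(t-\Theta,\Sigma)$ satisfies $\Phi\sim H^2$ and $|\na\Phi|\ls\Phi$. For $\rho\ge1$ the leading terms in $\cB\Phi$ cancel, by the equations for $\Theta$ and $\Sigma$. What remains is
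\[
\cB\Phi=a\big(2\Upsilon_{\tau\sigma}\,\pa_\rho\Theta\,\pa_\rho\Sigma-\Upsilon_{\sigma\sigma}(\pa_\rho\Sigma)^2\big)=O(a/r)\,\Phi .
\]
Let $\psi=\theta(z)^4$ with $z=(t-s)/\Theta$. Then $|\na\psi|\ls\psi/r$, and for $\rho\ge1$
\[
\cB\psi=\pa_z(\theta^4)\,\frac{1-z}\Theta+O(a/r^2)\,\psi .
\]
The first term on the right is nonnegative. Hence $\cB(\psi\Phi)\ge-C(a/r)\psi\Phi$. This inequality is immediate for $\rho\le1$. So $\psi\Phi$ is a supersolution of $\cB+U$ when $M\ge C$, and it equals $\Phi$ at $t=s$.
\end{proof}

\subsection{Gain of regularity}
\begin{lem}\label{bern}
Let $f\in C_c^\infty(\TT^3\times\R^3)$ and $f^\sharp=\sup_x|f|^2$. For $t\ge1$ and $0\le j\le3$,
\[
|V^jS_tf|+|XV^jS_tf|\ls\min\{t,\Theta\}^{-j/2}(S_tf^\sharp)^{1/2}.
\]
\end{lem}
\begin{proof}
{\it Step 1: Commutators.} Write $\fS V$ for combinations of the $V_i$ with coefficients in $\fS$, and similarly for other fields. Direct computation gives $V_i\fS\subset a^{1/2}\fS$ and
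\begin{gather*}
[V_i,V_j]\in a^{1/2}\fS V,\qquad[V_i,X_j]\in r^{-1/2}\fS X,\\
[c_0a\,v\cdot\na_v,V_i]\in a\fS V,\qquad[c_0a\,v\cdot\na_v,X_i]\in a\fS X .
\end{gather*}
The largest terms in $[V_i,X_j]$ have the form $r^{-3}v_k\pa_{x_l}$. In the second line we use that $c_0a$ is radial.

In general we set $\nu=1/r$. If $f$ does not depend on $x$, we may instead set $\nu=a$ and omit the fields $X$. For $K\ge1$ let
\[
\zeta=\frac t{1+K\nu t},\qquad Z=(\zeta^{1/2}V,\ \zeta^{3/2}X).
\]
Then $0<\pa_t\zeta\le1$ and $\nu\zeta\le1/K$. Also $|\pa_v^\gamma\zeta|\ls r^{-|\gamma|}\zeta$ and $\pa_t\zeta\in\fS$, uniformly in $t$ and $K$. It follows from \eqref{Aform} that $[V,Z]\in\nu^{1/2}\fS Z$ and
\[
[\cB,Z]-\zeta^{-1}\mathsf MZ\in\nu^{1/2}\fS VZ+\nu\fS Z,\qquad
\mathsf M=\begin{pmatrix}\frac12\pa_t\zeta&-1\\0&\frac32\pa_t\zeta\end{pmatrix}.
\]
Let $\xi_j=Z^jS_tf$ be the tensor of all derivatives of length $j$, for $0\le j\le8$. Let $\mathsf M_j$ be the sum of the actions of $\mathsf M$ on its $j$ slots. Commuting one field at a time, we find $(\cB+U)\xi_j=\zeta^{-1}\mathsf M_j\xi_j+R_j$, where
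\[
|R_j|\ls K^{-1/2}\zeta^{-1}\sum_{1\le i\le j}\big(|\xi_i|+\zeta^{1/2}|V\xi_i|\big)+U\sum_{0\le i<j}|\xi_i| .
\]

{\it Step 2: A pointwise functional.} Consider the positive definite form
\[
q(\xi^V,\xi^X)=5|\xi^V|^2+4\Re\,(\xi^V\cdot\overline{\xi^X})+|\xi^X|^2,
\]
and let $q_j$ be its $j$-th tensor power. If $j\ge1$ and all slots of $\xi$ are of type $X$, then
\[
q_j(\mathsf M_j\xi,\xi)=j\big(\tfrac32\pa_t\zeta-2\big)|\xi|^2\le-\tfrac12|\xi|^2 .
\]
In every other component of $\xi_j$ a field $V$ can be moved to the front. Such a component is therefore bounded by $C\zeta^{1/2}|V\xi_{j-1}|+CK^{-1/2}\sum_{1\le i<j}|\xi_i|$. Using the product rule $\cB(gh)=g\cB h+h\cB g-2A\na g\cdot\na h$, we obtain for $j\ge1$
\[
(\cB+2U)q_j(\xi_j)\le-c|V\xi_j|^2-\frac c\zeta|\xi_j|^2+C|V\xi_{j-1}|^2+\frac C{K\zeta}\sum_{1\le i<j}|\xi_i|^2+C|\xi_j||R_j| .
\]
For $j=0$ only the first term is present. Put $E=\sum_{j=0}^8\eta^jq_j(\xi_j)$. Choose $\eta$ small and then $K$ large, both independently of $M$. This gives
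\begin{equation}\label{Eineq}
(\cB+\tfrac32U)E\le-c\sum_{j\ge0}|V\xi_j|^2-\frac c\zeta\sum_{j\ge1}|\xi_j|^2 .
\end{equation}
Since $E(0)=|f|^2$, comparison gives $E\le S_tf^\sharp$. Now $\zeta\sim\min\{t,1/\nu\}$. So the lemma is proved for $t\le r$, and for all $t$ when $f$ does not depend on $x$.

{\it Step 3: Nonzero modes.} Let $f_k=\hat f_k(v)e^{ik\cdot x}$ with $k\ne0$, and take $\nu=1/r$. For $t\ge r$ we have $|\xi_1|^2\ge a\zeta^3|\xi_0|^2\gtrsim|\xi_0|^2$. There the right side of \eqref{Eineq} is at most $-c\sum_j|V\xi_j|^2-cE/r$.

Let $\psi=\theta(t/(K_1r))^{-4}$ with $K_1\ge1$. It equals $1$ for $t\le2K_1r$. Elsewhere $|\cB\psi|\ls((K_1r)^{-1}+a)\psi$ and $|V\psi|\ls a^{1/2}\psi$. For large $K_1$ and $M$ we have $C((K_1r)^{-1}+a)\le c/r+U/2$. Hence $(\cB+U)(\psi E)\le0$, and $E\ls\langle t/r\rangle^{-4}S_tf^\sharp$.

For $t\ge r$, four extra fields $\zeta^{3/2}a^{1/2}\pa_x$ produce a factor $\gtrsim|k|^4$. Thus
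\[
|V^jS_tf_k|+|XV^jS_tf_k|\ls|k|^{-4}r^{-j/2}(r/t)^2(S_tf^\sharp)^{1/2}\le|k|^{-4}t^{-j/2}(S_tf^\sharp)^{1/2}.
\]
Sum over $k$ and add the zero mode.
\end{proof}

\subsection{Estimate for the local equation}
\begin{prop}\label{local}
If $\|g_0\|_*<\infty$ and $N\in\YY$, then the problem $(\cB+U)g=N$, $g(0)=g_0$, has a unique solution in $\XX$, and $\|g\|_\XX\ls\|g_0\|_*+\|N\|_\YY$.
\end{prop}
\begin{proof}
Uniqueness follows from the $L^2(\mu)$ estimate. By \eqref{w1}, the function $g_{\rm in}=\chi(t)g_0(x-tv,v)$ satisfies $\|g_{\rm in}\|_\XX+\|(\cB+U)g_{\rm in}\|_\YY\ls\|g_0\|_*$. So we may assume $g_0=0$. After truncation and mollification, we may also assume that $N$ is smooth in $(x,v)$ and compactly supported in $v$; the bounds pass to the limit. Let $\|N\|_\YY=1$, and split $g(t)=\int_0^tS_{t-s}N(s)\,ds$ at $s_0=\max\{t-1,0\}$.

Consider first the part $s\ge s_0$. As a function of its upper limit, extended by zero before $s_0$, it solves the equation with source $1_{s>s_0}N$. By Lemma \ref{barrier} it is bounded by $Cm$. Apply Lemma \ref{schauder} in the variables \eqref{chart}. This bounds the norms $\|V^j\cdot\|_v$ for $j\le2$, and the $C^{2/3}_{\tilde x}$ norm, by $C\lambda^{-\alpha}m$.

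For $s\le t-1$, Lemmas \ref{barrier} and \ref{bern} give
\[
\|V^jS_{t-s}N(s)\|_v\ls\min\{t-s,\Theta\}^{-j/2}\Big(\frac T{1+s}\Big)^{19/20}\Big\langle\frac{t-s}\Theta\Big\rangle^{-2}m(t,v),\qquad j\le2 .
\]
Integrate separately over $s\le t/2$ and $s\ge t/2$, and recall that $1/\lambda\sim\min\{T,\Theta\}$. The result is $\ls\lambda^{j/2-1}m$ for $j=0,1$, and $\ls\ln(2+1/\lambda)\,m\ls\lambda^{-\alpha}m$ for $j=2$. The bound for $j=0$ also holds for $|XS_{t-s}N(s)|$. The last term of $\|g\|_\XX$ is now controlled by \eqref{w1}, since $\mu^{1/2}$ absorbs all powers of $r$.
\end{proof}

\section{Upper bound estimate}
For a function $h(t,x,\omega,u)$ and a weight $W(t,u)$, we write $h=\cO(W)$ if $|h|\ls W$ and, for $|u-\tilde u|\le1$,
\[
|h(t,x,\omega,u)-h(t,\tilde x,\omega,\tilde u)|\ls\ju^{3\alpha}W\,\big(|x-\tilde x|^{\alpha/3}+|u-\tilde u|^\alpha\big).
\]
For our weights $\cO(W_1)\cO(W_2)=\cO(W_1W_2)$, and a smooth function of $\cO(1)$ quantities is $\cO(1)$. Let $\Omega=\omega\times\na_\omega$ act at fixed $u$. We call $h$ \emph{admissible} if its derivatives of order $j\le2$ in $(\pa_u,\Omega)$ are $\cO(w_j)$.

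If $\|g\|_\XX\le1$, then $\bar g$ is admissible. Indeed, the derivatives of $g$ of order $j$ in $(\na_v,v\times\na_v)$ are bounded by $Cw_j$. Since $|\xi|_v\ls r^{3/2}|\xi|$, their Euclidean H\"older quotients are bounded by $Cr^{3\alpha}w_j$. Moreover
\[
\bar g'=\omega\cdot\overline{\na_vg},\qquad\Omega\bar g=\overline{v\times\na_vg}.
\]
Finally, $\bar g$ is the Gaussian average of $g(u\omega+\xi)$ over $\xi\perp\omega$, and each weight at $u\omega+\xi$ is at most $e^{C|\xi|}$ times its value at $u$.

\subsection{Upper bound of the nonlocal linear term}
Put $m_*=(r^3\lambda)^{-\alpha}m$, so that $r^{-3\alpha}m\ls m_*\ls m$. Since $\lambda(t,u)\gtrsim\lambda(t,v)$ for $|u|\le\rho$, \eqref{avg} yields
\begin{equation}\label{back}
h=\cO(m_*),\quad|c|+|\na_vc|\ls p\quad\Longrightarrow\quad\Big\|\int_{\Sp}c(\omega,v)\,h\,d\omega\Big\|_\YY\ls1 .
\end{equation}

\begin{lem}\label{lemK}
Let $h$ be admissible. Let $\mathsf d$ be independent of $\omega$, with $\mathsf d=\cO(\ju^{-3})$ and $\mathsf d'=\cO(\ju^{-4})$. Then $\|K[\mathsf d,h]\|_\YY\ls1$. If $\mathsf d$ vanishes for $|u|\le R$, the bound improves to $\ell(R)^{-1/4}$.
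\end{lem}
\begin{proof}
For any $C^1$ function $q(\omega,u)$,
\begin{equation}\label{trade}
\cR^*(q')=\int_{\Sp}\Big(\frac{q'-n\cdot\Omega q}{\jn^2}+\frac{2u\,q}{\jn^4}\Big)d\omega .
\end{equation}
To see this, let $\tilde\Omega$ be the angular derivative at fixed $v$, so that $\tilde\Omega q=\Omega q+nq'$. Then $\jn^2q'=q'+n\cdot(\tilde\Omega q-\Omega q)$. Integrate by parts, using $\tilde\Omega\cdot(n\jn^{-2})=-2u\jn^{-4}$.

Take $q=\mathsf d\,h'-u\,\mathsf d\,h$. Then $(\pa_u-u)(\mathsf d\,h')=q'+(u\mathsf d)'h$. The functions $\ju^{-1}(q,q',\Omega q)$ and $(u\mathsf d)'h$ are all $\cO(\ju^{-4}w_2+\ju^{-3}w_1)$. Since $r^3\lambda\gtrsim\ell$,
\[
r^{-4}w_2+r^{-3}w_1=\big(r^{3\alpha-1}+(r^3\lambda)^{\alpha-1/2}\big)m_*\ls\ell^{-1/4}m_* .
\]
Now apply \eqref{trade} and \eqref{back}.
\end{proof}

\begin{prop}\label{compact}
For every $\eta>0$,
\[
\|(U-\cK)g\|_\YY\le\eta\|g\|_\XX+C_\eta\sup_tT^{6/5}\|g(t)\| .
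\]
\end{prop}
\begin{proof}
Let $\|g\|_\XX=1$ and $\mathsf d=\chi(u/R)d_0$. By Lemmas \ref{lemD} and \ref{lemK},
\[
\|K[d_0-\mathsf d,\bar g]\|_\YY\ls(L^{-1}+R^{-1})\,\ell(R)^{-1/4}\ls(\ln R)^{-1/4},
\]
uniformly in $L\ge1$. Fix $R$ so that this is small. By \eqref{w1},
\[
\|K[\mathsf d,\bar g]\|_v\le C_Rr^{-1}T^{-6/5}\le C_Rr^{-1/4}m,\qquad\|Ug\|_v\ls r^{-1}m .
\]
Both are small multiples of $m$ outside a large ball. On that ball $m\sim T^{-6/5}$, and $\|\cdot\|_v$ is equivalent to the local Euclidean $C^{\alpha/3,\alpha}_{x,v}$ norm. There we write
\[
K[\mathsf d,\bar g](v)=\sum_{|\gamma|\le2}\int k_\gamma(v,z)\,\pa_v^\gamma(\mu g)(v+z)\,dz,\qquad k_\gamma=\int_{\Sp}c_\gamma(\omega,u)\,\delta(\omega\cdot z)\,d\omega,
\]
with smooth $c_\gamma$. Each $k_\gamma$ is smooth for $z\ne0$ and homogeneous of degree $-1$ in $z$. The part $\chi(|z|/\sigma)k_\gamma$ contributes $O(\sigma^2T^{-6/5})$ to the H\"older norm. In the remaining part we move the derivatives onto the kernel, which gives the bound $C_\sigma\|\mu^{1/2}g\|_{C^\alpha}$. The term $Ug$ obeys a bound of the same form. Choose $\sigma$ small, and conclude with the interpolation inequality
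\[
\|\mu^{1/2}g\|_{C^\alpha}\le\eta_1\|\mu^{1/2}g\|_{C^{1/3}}+C_{\eta_1}\|g\| .\qedhere
\]
\end{proof}

\subsection{Upper bound of the nonlinear term}
Let $\varrho=\int g\mu\,dv$. Lemma \ref{hilbert} describes $P-P_0$ and introduces a remainder $\Xi$, which is linear in $g$.

\begin{lem}\label{split}
Let $\delta=\|g\|_\XX$ be small. Then $|y|\ls\delta$, and $d_1:=d-d_0=d_\varrho+d_2$, where:
\begin{enumerate}
\item[(a)] $d_\varrho$ does not depend on $\omega$. The functions $d_\varrho$ and $\ju d_\varrho'$, and their H\"older quotients in $(x,u)$, are bounded by $C\delta L^{-1}T^{-6/5}\ju^{-3}$, with no factor $\ju^{3\alpha}$.
\item[(b)] $d_2=\delta\,\cO(\ju^{-4}w_1)$ and $d_2'=\delta\,\cO(\ju^{-4}w_2)+\cO(1)\,\Xi$.
\end{enumerate}
For two such functions $g$ and $\tilde g$, each term changes by at most the same bound with $\delta$ replaced by $\|g-\tilde g\|_\XX$. The coefficient of $\Xi$ changes by $\|g-\tilde g\|_\XX\,\cO(1)$.
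\end{lem}
\begin{proof}
Let $z=(\bar g,\phi',z_3)$, with $z_3$ from Lemma \ref{hilbert}. By that lemma and \eqref{w1},
\[
z=\delta\,\cO(w_1),\qquad z'=\delta\,\cO(w_2)+(0,0,\ju^3\Xi).
\]
We have $y=(z_1,\ z_2/\ju,\ z_3/\ju-\varrho)$. Since $z_1=\delta\,\cO(w_0)$, \eqref{w2} gives $y=\delta\,\cO(1)$, so Lemma \ref{lemD} applies. Set
\[
d_\varrho=L^{-1}\big(\cD(u,0,0,-\varrho)-\cD(u,0)\big).
\]
Then (a) follows from \eqref{Dbound} and $\|\varrho\|_{C^{\alpha/3}}\ls\delta T^{-6/5}$.

By Taylor's formula and both bounds in \eqref{Dbound},
\[
d_2=\mu_1z_1+L^{-1}\big(\cD(u,y)-\cD(u,0,0,-\varrho)\big)=\ju^{-4}\,\mathsf G(u,\varrho,y)\cdot z,
\]
where $\mathsf G$ and all its derivatives are bounded. This gives (b), because $w_1(w_1+w_2/r)\ls w_2$. All these expressions are smooth in the quantities $\bar g,\bar g',\bar g'',\varrho,z_3,z_3'$, which are linear in $g$. The bounds on differences follow by the mean value theorem.
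\end{proof}

\begin{prop}\label{nonlin}
If $\|g\|_\XX$ and $\|\tilde g\|_\XX$ are small, then
\[
\|\cN(g)-\cN(\tilde g)\|_\YY+\|\cN(g)-\cN(\tilde g)\|_\WW\ls(\|g\|_\XX+\|\tilde g\|_\XX)\|g-\tilde g\|_\XX .
\]
\end{prop}
\begin{proof}
Expanding \eqref{eqg} gives $\cN=\cN_1+\cN_2+\cN_3$, with
\begin{align*}
\cN_1&=\int_{\Sp}\big(d_1D_\omega^2g+b\,D_\omega g\big)d\omega,\qquad b=d_1'-ud_1-d\phi',\\
\cN_2&=-K[d_0,\phi-\bar g]-gK[d_0,\phi]-(1+g)K[d_\varrho,\phi],\\
\cN_3&=-(1+g)\,\cR^*\big[(\pa_u-u)(d_2\phi')\big].
\end{align*}
We prove the bound for $\tilde g=0$, with $\delta=\|g\|_\XX$. Each estimate below is a product estimate. The general case therefore follows by varying one factor at a time and using Lemma \ref{split}.

Each term contains two factors bounded by $C\delta r^CT^{-6/5}$. Hence $|\cN|\ls\delta^2r^CT^{-12/5}$, which gives the bound in $\WW$. It remains to estimate the $\YY$ norm. We postpone the terms containing $\Xi$ to Step 3.

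{\it Step 1: $\cN_1$.} The identity $r^2D_\omega=(\omega+uv)\cdot\na_v+(v\times\omega)\cdot(v\times\na_v)$ shows that $D_\omega=c\cdot V$, where
\[
|c|+|\na_vc|+|\na_v^2c|\ls r^{1/2}\big(1+|u|\,\ell(v)^{-1/2}\big).
\]
Thus $\cN_1=\mathsf A:V^2g+\mathsf b\cdot Vg$, with
\[
\mathsf A=\int d_1\,c\otimes c\,d\omega,\qquad\mathsf b=\int(b\,c+d_1D_\omega c)\,d\omega .
\]
By Lemma \ref{split} and \eqref{w2},
\[
\|\mathsf A\|_v\ls\delta\int_0^r\Big(\frac{T^{-6/5}}{L\ju^3}\Big(1+\frac{u^2}{\ell(v)}\Big)+T^{-1/4}\ju^{-6/5+3\alpha}\Big)du\ls\delta T^{-1/4}.
\]
Apart from the $\Xi$ term, $b$ and $d_1$ are $\delta\,\cO(T^{-1/2}\ju^{-17/10})$. Hence
\[
\|\mathsf b\|_v\ls\delta T^{-1/2}r^{-1/2}\int_0^r\ju^{-7/10+3\alpha}du\ls\delta T^{-1/2}.
\]
Since $\lambda\ge1/T$, we get $\|\cN_1\|_v\ls\delta^2(T^{-1/4}\lambda^{-\alpha}+T^{-1/2}\lambda^{-1/2})m\ls\delta^2m$.

{\it Step 2: $\cN_2$ and $\cN_3$.} We have $\|g\|_v\ls\delta$, so multiplication by $g$ has norm $O(\delta)$ on $\YY$. By \eqref{w1} and \eqref{w2}, the functions $\phi/\delta$ and $(\phi-\bar g)/\delta^2$ are admissible. Lemma \ref{lemK} gives $\|\cN_2\|_\YY\ls\delta^2$.

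Apart from the $\Xi$ term, $(\pa_u-u)(d_2\phi')=\delta^2\cO(\ju^{-4}w_1w_2+\ju^{-3}w_1^2)$. By \eqref{w2},
\[
r^{-4}w_1w_2+r^{-3}w_1^2=(r^{-1}w_1\lambda^{-\alpha}+w_0)\,m\ls r^{-1/5}m\ls m_* .
\]
So \eqref{back} applies to $\cN_3$.

{\it Step 3: The terms containing $\Xi$.} For any $C$, the function $\ju^Ce^{-u^2/8}$ has norm $O(r^{-3/4})$ in $L^{4/3}(d\omega)$. We treat increments in $x$ and in $v$ separately, using Lemma \ref{hilbert} and H\"older's inequality. The $\Xi$ term then adds at most $C\delta r^{1/2}r^{-3/4}T^{-6/5}$ to $\|\mathsf b\|_v$. It adds at most $C\delta^2r^{-3/4}T^{-6/5}\ls\delta^2m$ to $\|\cN_3\|_v$. Both contributions are within the bounds above.
\end{proof}

\section{Global well-posedness and asymptotic formula}
\subsection{Estimate for the linear equation}
\begin{prop}\label{linear}
Let $\|g_0\|_*<\infty$ and $N\in\YY\cap\WW$, and let $g_0$ and each $N(t)$ have zero moments. Then
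\[
\pa_tg+v\cdot\na_xg+\cL g=N,\qquad g(0)=g_0,
\]
has a unique solution in $\XX$, and $\|g\|_\XX\ls\|g_0\|_*+\|N\|_\YY+\|N\|_\WW$.
\end{prop}
\begin{proof}
Write the equation as $(\cB+U)g=N+(U-\cK)g$, and iterate on a bounded interval $[0,t_*]$ using Proposition \ref{local}. Consider the difference of two consecutive iterates. Let $\mathsf x_i(t)$ be its $\XX$ norm on $[0,t]$, and $\mathsf y_i(t)$ the supremum of $T^{6/5}\|\cdot\|$ on $[0,t]$. Proposition \ref{compact} and the $L^2(\mu)$ contraction property give
\[
\mathsf x_{i+1}\le\tfrac12\mathsf x_i+C\mathsf y_i,\qquad\mathsf y_{i+1}(t)\le C(t_*)\int_0^t\mathsf x_i(s)\,ds .
\]
For large $K$, the quantity $\sup_te^{-Kt}\mathsf x_i+4C\sup_te^{-Kt}\mathsf y_i$ therefore decays geometrically. So a solution exists on every bounded interval. It has zero moments, and it is unique by Proposition \ref{hypo}.

We now prove a bound independent of $t_*$. Propositions \ref{local} and \ref{compact} give
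\begin{equation}\label{apriori}
\|g\|_\XX\ls\|g_0\|_*+\|N\|_\YY+\sup_tT^{6/5}\|g(t)\| .
\end{equation}
Since $|g|\ls\|g\|_\XX$, for every $R\ge1$ we have
\begin{equation}\label{interp}
\|g\|^2\le R\|g\|_A^2+Ce^{-R^2/4}\|g\|_\XX^2 .
\end{equation}
Multiply the inequality of Proposition \ref{hypo} by $(t_1+t)^{12/5}$, with $t_1$ large. Use \eqref{interp} with $R$ a small multiple of $t_1+t$ to absorb the derivative of the weight. Integration gives
\[
\sup_tT^{6/5}\|g(t)\|\le C(t_1)\big(\|g_0\|+\|N\|_\WW\big)+Ce^{-ct_1^2}\|g\|_\XX .
\]
For a large universal $t_1$, the last term is absorbed in \eqref{apriori}.
\end{proof}

\subsection{Global well-posedness and relaxation}
\begin{proof}[Proof of Theorem \ref{main} (1) and (2)]
Let $\delta=\|g_0\|_*$. Map $g$ to the solution of Proposition \ref{linear} with source $\cN(g)$, which has zero moments. By Proposition \ref{nonlin}, this map is a contraction of the ball $\|g\|_\XX\le\delta_1$ if $\delta_1$, and then $\delta_0$, are small. Its fixed point satisfies $\|g\|_\XX\ls\delta$ and is Lipschitz in $g_0$.

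The pointwise bounds follow from \eqref{w2}. Lemmas \ref{lemD} and \ref{split} give $\Psi\notin(-\infty,0]$, so $\varepsilon\ne0$. By interpolation, $\na_vg$, $\na_v^2g$ and $\cN(g)$ are continuous in all variables. So the solution is classical, and (1) is proved.

For (2), write $\cN(g)=\int(D_\omega-u)J\,d\omega$, where
\[
J=d_1\big(D_\omega g-(1+g)\phi'\big)-d_0(g-\bar g)\phi' .
\]
For any $J$, integration by parts gives
\begin{equation}\label{dual}
\Big\|\int(D_\omega-u)J\,d\omega\Big\|_{A'}^2\le\iiint\frac{J^2}{d_0}\,\mu\,d\omega\,dv\,dx .
\end{equation}
Lemma \ref{lemD} gives $|d_1|\ls\delta d_0$, so $|J|\ls\delta d_0(|D_\omega g|+|\bar g'|)$. By Jensen's inequality on each plane, $\|\cN(g)\|_{A'}\ls\delta\|g\|_A$. Proposition \ref{hypo} then yields $\frac d{dt}\cE+c\|g\|_A^2\le0$. With \eqref{interp}, this gives
\[
\cE(g(t))\ls\delta^2\big(e^{-ct/R}+e^{-R^2/4}\big)\qquad\text{for all }R\ge1 .
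\]
Take $R=T^{1/3}$.
\end{proof}

\subsection{Asymptotic formula for the limit}
\begin{proof}[Proof of Theorem \ref{main} (3)]
In this proof $\cL$, $\cN$ and the norms $\|\cdot\|_A$, $\|\cdot\|_{A'}$ are those of the Landau equation. Thus $d_0=\mu_1$, and the flux of $\cN(g)$ is $\mu_1(\bar g\,D_\omega g-g\,\bar g')$. By \eqref{dform}, the difference $h=g^\Lambda-g^\infty$ satisfies $h(0)=0$ and
\[
\pa_th+v\cdot\na_xh+\cL h=\int_{\Sp}(D_\omega-u)(J_1+J_2)\,d\omega,
\]
where
\begin{align*}
J_1&=\mu_1\big(\bar g^\Lambda D_\omega h-g^\Lambda\bar h'+\bar h\,D_\omega g^\infty-h\,(\bar g^\infty)'\big),\\
J_2&=L^{-1}\cD(u,y^\Lambda)\big(D_\omega g^\Lambda-(1+g^\Lambda)(\phi^\Lambda)'\big).
\end{align*}
By part (1), $|J_1|\ls\delta\mu_1\big(|D_\omega h|+|\bar h'|+r|\bar h|+\ju|h|\big)$. The Gaussian average of $r^2$ over a plane is $\ls\ju^2$, and $\cR^*(\mu_1\ju^2)\ls1/r$. So \eqref{dual} and Jensen's inequality bound the $A'$ norm of the $J_1$ term by $C\delta\|h\|_A$.

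By \eqref{Dbound} and \eqref{w1}, $|J_2|\ls\delta L^{-1}r^CT^{-6/5}$. Since $A\gtrsim r^{-3}I$, the $J_2$ term has $A'$ norm at most $C\delta L^{-1}T^{-6/5}$. For small $\delta_0$, Proposition \ref{hypo} gives
\[
\frac d{dt}\cE(h)\le C\delta^2L^{-2}T^{-12/5}.
\]
Integration in time completes the proof.
\end{proof}

\section{Appendix}
The first lemma is the interior estimate of Dong and Yastrzhembskiy \cite{DY}; see also \cite{HW}. It requires no regularity in time. Let $Q_s=(-s^2,0)\times B_{s^3}\times B_s$, and let $\|\cdot\|_{(s)}$ be the norm of $L^\infty_tC^{\alpha/3,\alpha}_{x,v}(Q_s)$.

\begin{lem}\label{schauder}
Let $f$ be smooth in $(x,v)$ and Lipschitz in $t$, and suppose that
\[
\pa_tf+v\cdot\na_xf-\mathsf a:\na_v^2f+\mathsf b\cdot\na_vf+\mathsf cf=N\qquad\text{in }Q_2 .
\]
Assume that $\mathsf a$ is uniformly elliptic and $\|(\mathsf a,\mathsf b,\mathsf c)\|_{(2)}<\infty$. Then, with a constant depending only on these bounds,
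\[
\|(f,\na_vf,\na_v^2f)\|_{(1)}+\|f\|_{L^\infty_{t,v}C^{2/3}_x(Q_1)}\ls\|f\|_{L^\infty(Q_2)}+\|N\|_{(2)} .
\]
\end{lem}

\begin{lem}\label{hilbert}
Let $\|g\|_\XX\le1$ and $z_3=\ju^3(P-P_0)+\ju\varrho$. Then
\[
z_3=\cO(T^{-6/5}),\qquad z_3'=\cO(T^{-6/5})+\ju^3\,\Xi,
\]
where $\Xi$ is linear in $g$. The function $\Xi$ and its local $\alpha$-H\"older quotient in $u$ are bounded by $CT^{-6/5}e^{-u^2/8}$. For all $t,x,\tilde x$ there is a function $\beta(\omega)$ with $\|\beta\|_{L^4(\Sp)}\ls1$ such that
\[
|\Xi(t,x,\omega,u)-\Xi(t,\tilde x,\omega,u)|\le T^{-6/5}e^{-u^2/8}\beta(\omega)\,|x-\tilde x|^{\alpha/3}.
\]
\end{lem}
\begin{proof}
Let $h=\cR(\mu g)$. By \eqref{w1}, the functions $h,h',h''$ are $\cO(T^{-6/5}e^{-u^2/3})$. Split
\[
P-P_0=k_\infty*h+k_0*h',\qquad k_\infty=\Big(\frac{1-\chi(u)}u\Big)',\qquad k_0={\rm p.v.}\frac{\chi(u)}u .
\]
We have $\int h\,du=\varrho$, and $|\pa_u^i(k_\infty(u-s)+\ju^{-2})|\ls\langle s\rangle^C\ju^{-3}$ for $i\le2$. Hence $\ju^3k_\infty*h+\ju\varrho$ and its derivative are $\cO(T^{-6/5})$.

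The odd distribution $k_0$ is the derivative of a compactly supported $L^1$ function. So $k_0*h'=\cO(T^{-6/5}e^{-u^2/4})$. Its derivative is $\Xi:=k_0*h''$. Convolution with $k_0$ is bounded on $C^\alpha(\R)$, which gives the bounds on $\Xi$ at fixed $x$.

For the increment in $x$, recall that $h''=\sum_{i,j}\omega_i\omega_j\cR\pa_{ij}(\mu g)$. It therefore suffices to prove that $|f|\le\mu^{2/3}$ implies
\[
|k_0*\cR f|\le e^{-u^2/8}\beta(\omega),\qquad\|\beta\|_{L^4}\ls1 .
\]
Write $k_0=\sum_{j\ge0}\psi_j$, where $\psi_j(u)=2^j\psi(2^ju)$ and $\psi(u)=(\chi(u)-\chi(2u))/u$. Clearly $|\psi_j*\cR f|\ls e^{-u^2/4}$. Since $\hat\psi(0)=0$, the Fourier slice theorem and Cauchy--Schwarz also give
\[
|\psi_j*\cR f|\ls\int_\R|\hat\psi(2^{-j}s)|\,|\hat f(s\omega)|\,ds\ls2^{-j/2}\beta_0(\omega),\qquad\beta_0^2=\int_\R|\hat f(s\omega)|^2s^2ds .
\]
By Plancherel's theorem, $\|\beta_0\|_{L^2(\Sp)}\ls\|f\|_{L^2}\ls1$. Take the geometric mean of the two bounds and sum over $j$. This proves the claim with $\beta=C\beta_0^{1/2}$.
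\end{proof}

\end{document}
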